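\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{assu}[thm]{Assumption}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{alg}[thm]{Algorithm}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\tv}{\mathrm{tv}}

\title{The optimal burn-in for MCMC under a spectral gap\\ at every temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to logarithmic factors, the burn-in needed to estimate a posterior expectation with prescribed precision and confidence. We assume that every tempered posterior has a Markov kernel with relaxation time at most $\tau$, and we let $B$ bound the range of the log-likelihood. The classical burn-in is then of order $\tau B$. On an arbitrary state space we give an annealing scheme that needs only $O(\tau\sqrt B\ln^3B)$ transitions. It needs no convexity, no mixing bound from cold starts and no given schedule, and it yields fixed-width confidence intervals for unbounded functions. We then prove that no algorithm can do substantially better. For a Gaussian prior and a smooth likelihood, estimating one posterior probability requires $\tau\sqrt B/\mathrm{polylog}(\tau B)$ oracle calls. This holds even if a call may be made at any point and returns an exact transition at any temperature, together with all derivatives of the log-likelihood. Polynomially many parallel calls do not remove the factor $\sqrt B$. When $B$ equals the dimension $d$, the optimal burn-in is thus $\sqrt d$ relaxation times, up to logarithms.
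\end{abstract}

\noindent\textbf{AMS subject classifications:} Primary 60J22, 65C05; secondary 68Q17, 62F15.

\noindent\textbf{Keywords:} MCMC estimation, burn-in, confidence intervals, spectral gap, simulated annealing, oracle complexity.

\section{Introduction}

Bayesian computation usually comes down to an integral
\[
I=\int_{\mathcal X}f(x)\,\pi(dx),\qquad \pi(dx)\propto e^{F(x)}\pi_0(dx).
\]
The prior $\pi_0$ is easy to sample and the log-likelihood $F$ can be evaluated pointwise, but the posterior $\pi$ is accessible only through a Markov chain $(X_i)$. The usual estimate discards $t$ states and averages $f$ over the next $n$. One would like the resulting number $\hat I$ to satisfy
\begin{equation}\label{eq:goal}
\Prob(|\hat I-I|\le\varepsilon)\ge1-\alpha .
\end{equation}

{\L}atuszy\'nski and Niemiro \cite{LN} derived explicit values of $t$ and $n$ from a geometric drift condition, and Rudolf \cite{Rud} did so from a spectral gap. If $\tau$ is the relaxation time, the averaging length $n$ is of order $\tau/\varepsilon^2$. The burn-in $t$ is $\tau$ times the logarithm of an initial distance from equilibrium. When the chain starts from the prior and $F$ ranges over an interval of length $B$, this logarithm can be of order $B$. In dimension $d$ one typically has $B$ of order $d$ or more, so at moderate precision almost all of the guaranteed cost is burn-in.

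We ask how much of this cost is necessary when the algorithm may be chosen freely. We work under the assumption that underlies annealing methods: each tempered distribution $\pi_\beta\propto e^{\beta F}\pi_0$, $0\le\beta\le1$, has a kernel with relaxation time at most $\tau$. The answer is
\[
\text{optimal burn-in}=\tau\sqrt B\quad\text{up to logarithmic factors.}
\]
The upper bound (Theorems \ref{thm:burn} and \ref{thm:conf}) holds on any state space. The lower bound (Theorem \ref{thm:lower}) holds for smooth densities on $\R^d$ and for all algorithms, whether or not they anneal or run Markov chains.

Cooling schedules of square-root length go back to Kalai and Vempala \cite{KV} and Lov\'asz and Vempala \cite{LV}, where convexity allows the schedule to be fixed in advance. \v{S}tefankovi\v{c}, Vempala and Vigoda \cite{SVV} showed that short schedules exist for general discrete Gibbs distributions and can be found adaptively from samples. Their aim was the normalising constant, for which a total cost linear in $B$ is acceptable. A quantum counterpart is given in \cite{HW}. If we have only a spectral gap, a circularity appears: samples at a trial temperature are cheap only when the step to that temperature is short, and this is what they were meant to test.

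The lower bounds for annealing in \cite{KV,SVV} concern the length of a schedule. Those in \cite{Kol,GLYYZ} count exact samples needed for the normalising constant. Neither kind excludes a different route to the posterior.

Lower bounds for arbitrary algorithms with gradient access were proved for log-concave targets in \cite{CDLLN}. Zhou and Suzuki \cite{ZS} obtained a bound linear in the condition number under a log-Sobolev inequality, and a bound $\exp(c\ln^{1/3}d)$ under strong log-concavity. These two bounds hold already from a warm start, so they do not measure burn-in; see also \cite{Serial}. For well-conditioned log-concave targets no positive power of $d$ is needed at all \cite{OAI}. Under a log-Sobolev inequality, polylogarithmically many parallel rounds suffice at bounded condition number \cite{ACV}; see \cite{Dog} for parallel lower bounds. Under a Poincar\'e inequality, the upper bounds of \cite{CCSW,GYHLTC} are linear in the logarithm of the initial distance.

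Each of our two bounds rests on one new device. For the upper bound, Lemma \ref{lem:test} identifies a probability that can be estimated at any trial temperature in a logarithmic number of relaxation times, however cold the start. Its value tells us whether the step was too long. For the lower bound, we build a likelihood in which one coordinate follows the inverse temperature like a clock and releases about $\sqrt B$ hidden directions one at a time. At any single temperature only one direction is undecided, so the spectral gap is preserved. An algorithm, however, must find them all in order.

Section \ref{sec:prelim} contains the assumption and three lemmas. The burn-in scheme is analysed in Section \ref{sec:burn} and applied to \eqref{eq:goal} in Section \ref{sec:conf}. Section \ref{sec:lower} proves the lower bound, with the Poincar\'e inequality for the hard instances deferred to the Appendix. Section \ref{sec:toy} gives a toy example.

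\subsection{Notation and Basic Definitions}

For a measure $\mu$, a kernel $P$ and a function $g$ we write $\mu g=\int g\,d\mu$, $Pg(x)=\int g(y)P(x,dy)$ and $\mu P=\int P(x,\cdot)\mu(dx)$. The total variation distance is $\|\mu-\nu\|_\tv=\sup_A|\mu(A)-\nu(A)|$. The tempered distributions are
\[
\pi_\beta(dx)=Z_\beta^{-1}e^{\beta F(x)}\pi_0(dx),\qquad 0\le\beta\le1,\qquad \pi=\pi_1 .
\]
The notation $O(\cdot)$ hides absolute constants only.

For a probability measure $\mu$ on $\R^d$, the \emph{Poincar\'e constant} $C_P(\mu)$ is the least $c$ with $\Var_\mu g\le c\int|\nabla g|^2d\mu$ for all smooth bounded $g$ with bounded gradient. We use the following standard facts \cite{BGL}.
\begin{itemize}
\item[(P1)] The Poincar\'e constant of a product measure is the largest of the constants of its factors.
\item[(P2)] Multiplying a density by a function with values in $[e^{-1},e]$ and renormalising changes $C_P$ by a factor of at most $e^2$.
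\item[(P3)] A density proportional to $e^{\psi(z)-z^2/2}$ on an interval, with $\psi$ concave, has $C_P\le1$.
\item[(P4)] The Langevin diffusion $dX=\nabla\ln\mu(X)\,du+\sqrt2\,dW$, run for time $u$, contracts mean-zero functions in $L^2(\mu)$ by the factor $e^{-u/C_P(\mu)}$.
\end{itemize}

\section{A Tempering Condition and Preliminary Lemmas}\label{sec:prelim}

\begin{assu}\label{ass}
We know an integer $B\ge2$ and a number $\tau\ge1$ with the following properties.
\begin{itemize}
\item[(A.1)] Range. We can sample from $\pi_0$ and evaluate $F$. Moreover $F\le0$ and $\pi_0(F\ge-B)\ge1/2$.
\item[(A.2)] Spectral gap. For each $\beta\in[0,1]$ we can simulate a kernel $P_\beta$ with stationary distribution $\pi_\beta$, such that
\[
\|P_\beta g\|_{L^2(\pi_\beta)}\le e^{-1/\tau}\|g\|_{L^2(\pi_\beta)}\qquad\text{whenever }\pi_\beta g=0 .
\]
\end{itemize}
\end{assu}

The function $F$ may be unbounded below, and the kernels need not be reversible. For a reversible kernel, geometric ergodicity, and hence the usual drift condition, implies an inequality of the form (A.2) \cite{RR}.

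\begin{lemma}\label{lem:warm}
If a probability measure $\nu$ satisfies $\nu\le M\pi_\beta$, then for every measurable $A$,
\[
|\nu P_\beta^t(A)-\pi_\beta(A)|\le e^{-t/\tau}\sqrt{M\pi_\beta(A)} .
\]
\end{lemma}

\begin{proof}
The difference equals $\int(d\nu/d\pi_\beta)\,P_\beta^t(\mathbf 1_A-\pi_\beta(A))\,d\pi_\beta$. Apply the Cauchy--Schwarz inequality, (A.2) and $\int(d\nu/d\pi_\beta)^2d\pi_\beta\le M$.
\end{proof}

If $-B\le F\le0$, then $\pi_0\le e^B\pi$, and Lemma \ref{lem:warm} gives the classical burn-in of order $\tau B$. The next lemma lets us reuse a single chain after making decisions based on it.

\begin{lemma}\label{lem:refresh}
Let $X\sim\pi_\beta$, and let $Y$ be a random variable with at most $k$ values. Given $(X,Y)$, draw $X'\sim P_\beta^t(X,\cdot)$. Then the law of $(Y,X')$ is within total variation distance $\sqrt k\,e^{-t/\tau}$ of the product of the law of $Y$ and $\pi_\beta$.
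\end{lemma}

\begin{proof}
Put $p_y=\Prob(Y=y)$. Given $Y=y$, the law of $X$ is at most $\pi_\beta/p_y$. By Lemma \ref{lem:warm} the distance is at most $e^{-t/\tau}\sum_y\sqrt{p_y}\le\sqrt k\,e^{-t/\tau}$.
\end{proof}

The key observation is that the two factors under the square root in Lemma \ref{lem:warm} can be made to cancel.

\begin{lemma}\label{lem:test}
Fix $\beta\in[0,1)$ and $m\in[-B,0]$ with $\pi_\beta(F\ge m)\ge1/3$, and let $\nu=\pi_\beta(\cdot\mid F\ge m)$. For $\beta'=\beta+\Delta\in(\beta,1]$ put
\[
A=\{F\le m+2/\Delta\},\qquad M(\beta')=\pi_\beta\big(e^{\Delta(F-m)}\big),
\]
and put $M(\beta)=1$. Then
\begin{gather}
\nu\le3M(\beta')\,\pi_{\beta'},\qquad M(\beta')\,\pi_{\beta'}(A)\le e^2,\label{eq:M}\\
|\nu P_{\beta'}^t(A)-\pi_{\beta'}(A)|\le5e^{-t/\tau}.\label{eq:cold}
\end{gather}
Moreover $M(\beta')\le e\,M(\beta'-1/B)$ if $\Delta\ge1/B$.
\end{lemma}

\begin{proof}
We have $d\pi_\beta/d\pi_{\beta'}=M(\beta')e^{-\Delta(F-m)}$. This is at most $M(\beta')$ on $\{F\ge m\}$ and at least $M(\beta')e^{-2}$ on $A$, which gives \eqref{eq:M}. Lemma \ref{lem:warm} then gives \eqref{eq:cold}, since $\sqrt{3e^2}<5$. The last claim follows from $F-m\le B$.
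\end{proof}

Thus $\pi_{\beta'}(A)$ can be estimated quickly even when $M(\beta')$ is exponentially large. If this probability is not small, then $\nu$ is a warm start for $\pi_{\beta'}$. If it is small, then typical values of $F$ have risen by order $1/\Delta$.

\section{Burn-in Bounds}\label{sec:burn}

The algorithm keeps a state $X$ and an inverse temperature $\beta$ on the grid $\{0,1/B,\dots,1\}$. It has two integer parameters, $N$ and $t$. A \emph{trial} consists of computing an outcome from $X$ and then advancing $X$ by $t$ steps of $P_\beta$.

\begin{alg}[Annealed burn-in]\label{alg}
Set $\beta=0$ and draw $X\sim\pi_0$. Repeat the following \emph{stage} until $\beta=1$, and then return $X$.
\begin{enumerate}
\item \emph{Level.} Make $N$ trials with outcome $\max\{\lfloor F(X)\rfloor,-B\}$. Let $m$ be an outcome that is a sample median.
\item \emph{Search.} To \emph{test} a grid point $\beta'=\beta+\Delta>\beta$, make $N$ trials with the following outcome. It is $1$ if $F(X)\ge m$ and an auxiliary chain, started at $X$ and run for $t$ steps of $P_{\beta'}$, ends in $\{F\le m+2/\Delta\}$. Otherwise it is $0$. Accept $\beta'$ if the mean outcome is at least $1/15$, and reject it otherwise.

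Test $\beta'=1$. If it is accepted, put $\beta^+=1$. If not, regard $\beta$ as accepted and find by bisection a rejected point $\beta^+$ such that $\beta^+-1/B$ is accepted.
\item \emph{Move.} Make trials with outcome $\mathbf 1\{F(X)\ge m\}$. At the first outcome $1$, advance $X$ by $t$ steps of $P_{\beta^+}$ instead of $P_\beta$, and set $\beta=\beta^+$.
\end{enumerate}
Stop and return the current $X$ if Step 3 produces $N$ zeros, or once $\lfloor\sqrt B\rfloor+1$ stages have been completed.
\end{alg}

\begin{thm}[Burn-in]\label{thm:burn}
Under Assumption \ref{ass}, let $0<\eta<1$ and
\[
N=\lceil450\ln(32B/\eta)\rceil,\qquad t=\lceil\tau\ln(1000B^2N/\eta)\rceil .
\]
Then the law of the output of Algorithm \ref{alg} is within total variation distance $\eta$ of $\pi$. The algorithm uses at most
\begin{equation}\label{eq:cost}
2tN(\sqrt B+1)(\log_2B+4)=O\big(\tau\sqrt B\,\ln B\,\ln^2(B/\eta)\big)
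\end{equation}
transitions. With probability at least $1-\eta$ the number of stages is also at most $1+30\Lambda$, where
\[
\Lambda=\int_0^1\sqrt{\Var_{\pi_\beta}F}\,d\beta .
\]
\end{thm}

\begin{remark}
The quantity $\Lambda$ is the thermodynamic length of the tempering path, and the algorithm does not need to know it. By the last assertion, a very crude value of $B$ costs only logarithmic factors when $\Lambda$ is small.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:burn}]
A stage consists of at most $\log_2B+4$ batches of at most $N$ trials, and a trial uses at most $2t$ transitions. This proves \eqref{eq:cost}. It also shows that there are at most $8B$ batches in all.

\emph{Sound records.} The \emph{record} is the sequence of outcomes so far. It determines $\beta$, $m$ and the point being tested. Call it \emph{sound} if the following three conditions hold, with the notation of Lemma \ref{lem:test}.
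\begin{itemize}
\item[(a)] Every level $m$ satisfies $\pi_\beta(F\ge m)\ge1/3$ and $\pi_\beta(F<m+1)\ge1/3$.
\item[(b)] In every completed test, the mean outcome is within $1/30$ of $\pi_\beta(F\ge m)\,\nu P^t_{\beta'}(A)$.
\item[(c)] Step 3 has never produced $N$ zeros.
\end{itemize}
Since $5e^{-t/\tau}\le1/60$, inequality \eqref{eq:cold} shows that in a sound record
\begin{equation}\label{eq:accrej}
\pi_{\beta'}(A)\ge\tfrac1{60}\ \text{ if the test accepts }\beta',\qquad
\pi_{\beta'}(A)<\tfrac{19}{60}\ \text{ if it rejects }\beta' .
\end{equation}
By \eqref{eq:M}, accepted points have $M\le60e^2$. The point $\beta^+$ or its predecessor is accepted. Hence $M(\beta^+)\le60e^3$, and Lemma \ref{lem:warm} gives
\begin{equation}\label{eq:move}
\|\nu P_{\beta^+}^t-\pi_{\beta^+}\|_\tv\le\sqrt{180e^3}\,e^{-t/\tau}\le61e^{-t/\tau}.
\end{equation}

\emph{Number of stages.} Suppose that in a sound record the stages $1,\dots,J$ all end at rejected points. Let $m_j$ be their levels and $\Delta_j\le1$ their increments of $\beta$, and put $m_{J+1}=0$. At the end of stage $j$,
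\[
\pi_{\beta^+}(F<m_{j+1}+1)\ge\tfrac13>\pi_{\beta^+}(F\le m_j+2/\Delta_j).
\]
The first inequality is (a) for $j<J$, and it follows from $F\le0$ for $j=J$. The second is \eqref{eq:accrej}. Therefore $m_{j+1}-m_j>2/\Delta_j-1\ge1/\Delta_j$, and
\[
J^2\le\Big(\sum_{j\le J}\Delta_j\Big)\Big(\sum_{j\le J}\Delta_j^{-1}\Big)\le B .
\]
A stage ending at an accepted point ends at $\beta=1$. So a sound run reaches $\beta=1$ within $\lfloor\sqrt B\rfloor+1$ stages.

In a stage ending at a rejected point we also have $\pi_\beta(A)\ge1/3$ by (a), so $\pi_\beta(A)-\pi_{\beta^+}(A)>1/60$. For $u>0$,
\[
\Big|\frac{d}{du}\pi_u(A)\Big|=|\operatorname{Cov}_{\pi_u}(\mathbf 1_A,F)|\le\tfrac12\sqrt{\Var_{\pi_u}F}.
\]
Hence there are at most $30\Lambda$ such stages.

\emph{An ideal algorithm.} Modify the algorithm so that each advance of $X$ is replaced by an independent exact draw from the stationary distribution of the kernel concerned. The auxiliary chains are unchanged. Given the earlier record, the outcomes in a batch are now independent and identically distributed.

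By Hoeffding's inequality, a test violates (b) with probability at most $2e^{-N/450}$. By the same inequality, except with probability $2e^{-N/18}$, the sample median $m$ of $\bar F=\max\{\lfloor F\rfloor,-B\}$ satisfies $\pi_\beta(\bar F\ge m)\ge1/3$ and $\pi_\beta(\bar F\le m)\ge1/3$. This gives (a). In the case $m=-B$ we use $\pi_\beta(F\ge-B)\ge\pi_0(F\ge-B)\ge1/2$. Given (a), Step 3 violates (c) with probability at most $(2/3)^N$. The ideal record is therefore sound with probability at least $1-16Be^{-N/450}\ge1-\eta/2$. Conditionally on this event the output has law $\pi$.

\emph{Comparison.} For the analysis, stop both algorithms with a failure symbol as soon as the record ceases to be sound. Consider the hybrid that is ideal during the first $i$ trials and real afterwards. Hybrids $i-1$ and $i$ differ only in the advance made in trial $i$. Just before that trial, given the record, $X$ has law exactly $\pi_\beta$. What happens after it depends only on the record and the new state.

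If the trial belongs to Step 1 or 2, Lemma \ref{lem:refresh} bounds the distance between the two hybrids by $\sqrt{B+1}\,e^{-t/\tau}$. If it belongs to Step 3, the outcome $0$ contributes at most $e^{-t/\tau}$ by the same argument, and the outcome $1$ contributes at most $61e^{-t/\tau}$ by \eqref{eq:move}. Summing over at most $8BN$ trials, the stopped real and ideal algorithms are within
\[
8BN\cdot62\sqrt B\,e^{-t/\tau}\le\eta/2
\]
in total variation. So for every measurable $E$, the real record is sound and the real output lies in $E$ with probability at least $\pi(E)-\eta$. This proves the remaining assertions.
\end{proof}

\section{Confidence Estimation}\label{sec:conf}

We combine Algorithm \ref{alg} with the median of averages, as in \cite{JVV,LN}. The function $f$ may be unbounded.

\begin{thm}[Confidence estimation]\label{thm:conf}
Under Assumption \ref{ass}, suppose $\Var_\pi f\le\sigma^2$ with $\sigma>0$. Let $q$ be the least odd integer with $q\ge8\ln(1/\alpha)$, and let $n=\lceil24\tau\sigma^2/\varepsilon^2\rceil$. Perform $q$ independent runs. In each run, obtain $X_0$ from Algorithm \ref{alg} with $\eta=1/8$, continue with $P_1$, and compute $n^{-1}\sum_{i=0}^{n-1}f(X_i)$. Then the median $\hat I$ of the $q$ averages satisfies \eqref{eq:goal}, and the total number of transitions is
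\begin{equation}\label{eq:total}
O\Big(\tau\Big(\sqrt B\ln^3B+\frac{\sigma^2}{\varepsilon^2}\Big)\ln\frac2\alpha\Big).
\end{equation}
\end{thm}

\begin{proof}
If $X_0\sim\pi$, then by (A.2) the average has variance at most
\[
\frac{\sigma^2}{n}\Big(1+2\sum_{k\ge1}e^{-k/\tau}\Big)\le\frac{3\tau\sigma^2}{n}\le\frac{\varepsilon^2}{8}.
\]
By Chebyshev's inequality and Theorem \ref{thm:burn}, each actual average misses $I$ by more than $\varepsilon$ with probability at most $1/4$. The median can miss only if at least half of the averages do. By Hoeffding's inequality this has probability at most $e^{-q/8}\le\alpha$.
\end{proof}

\section{A Lower Bound for All Algorithms}\label{sec:lower}

Let $\pi_0$ be the standard normal distribution on $\R^d$. Denote by $\mathcal C(d,B,L,\tau)$ the class of $F\in C^\infty(\R^d)$ such that
\[
-B\le F\le0,\qquad\|\nabla^2F\|_{\rm op}\le L-1,\qquad C_P(\pi_\beta)\le\tau/L\quad\text{for all }\beta\in[0,1].
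\]
Each $\nabla\ln\pi_\beta$ is then $L$-Lipschitz, and $\tau$ is the usual condition number. Let $P_\beta$ be the Langevin diffusion for $\pi_\beta$, run for time $1/L$. By (P4), Assumption \ref{ass} holds with these $B$ and $\tau$.

In one \emph{call}, an algorithm chooses $\beta\in[0,1]$ and $x\in\R^d$. It receives an exact path of this diffusion of duration $1/L$, started at $x$ and driven by a fresh Brownian motion. It also receives $F$ and all its derivatives at every point of the path. A call therefore includes both a transition of $P_\beta$ and a derivative query of any order at $x$. Algorithms are measurable and may be randomised and adaptive. They know the parameters of the class, and computation between calls is free. Their cost is the maximal number of calls. Calls form a \emph{round} if they are all chosen before any of them is answered.

\begin{thm}[Lower bound]\label{thm:lower}
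There is an absolute constant $C$ with the following property. Suppose that
\[
\ell\ge\max\{1,\ln(\tau B)\},\qquad\tau\ge C\ell^3,\qquad B\ge C\ell^3,\qquad d\ge C\ell^4\sqrt B ,
\]
and let $f(x)=\sgn(x_1)$. Then for some $L\le C\ell^2$, every algorithm that achieves \eqref{eq:goal} with $\varepsilon=1/2$ and $\alpha=1/3$ for all $F\in\mathcal C(d,B,L,\tau)$ satisfies the following.
\begin{itemize}
\item[(i)] Its cost is at least $\tau\sqrt B/(C\ell^{9/2})$.
\item[(ii)] If its cost is at most $e^\ell$, it needs at least $\sqrt B/(C\ell^{3/2})$ rounds.
\end{itemize}
\end{thm}

Together with Theorem \ref{thm:conf} this determines the complexity. We record the case $B=d$.

\begin{cor}\label{cor:main}
Let $d$ be large, $B=d$, $\ln^4d\le\tau\le d^{100}$ and $d^{-1/4}\le\varepsilon\le1/2$. Consider the least cost at which \eqref{eq:goal} can be guaranteed with $\alpha=1/3$ for all $|f|\le1$ and all $F\in\mathcal C(d,d,L,\tau)$. Its supremum over $L$ equals $\tau\sqrt d$ up to powers of $\ln d$. The estimator of Theorem \ref{thm:conf} attains this order.
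\end{cor}

\begin{proof}
Apply Theorem \ref{thm:lower} with $\ell=101\ln d$, and \eqref{eq:total} with $\sigma=1$.
\end{proof}

\begin{remark}[Many short runs]
Since $\ell$ may be any large multiple of $\ln(\tau B)$, part (ii) applies to any polynomial number of parallel chains, even if they interact. The proof also shows that both bounds hold for drawing one sample within total variation distance $1/10$ of $\pi$. The hard instances have bounded $\nabla F$, so their diffusions satisfy a geometric drift condition with $V(x)=1+|x|^2$.
\end{remark}

\begin{remark}[Gradient queries]\label{rem:grad}
The lower bound applies in particular to algorithms that only evaluate $F$ and $\nabla F$. For an upper bound in that model, one can take for $P_\beta$ the proximal sampler with step $1/(2L)$. It satisfies (A.2) with relaxation time $O(\tau)$ \cite{CCSW}. One of its transitions requires a draw from a strongly log-concave density with condition number at most $3$. The two bounds then differ by logarithms and by the cost of one accurate draw of this kind, which is the subject of \cite{OAI,GYHLTC}.
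\end{remark}

\subsection{The hard instances}

Sequences of hidden directions are a standard tool in optimisation lower bounds \cite{CDHS}. Hiding one direction in a spherical cap is how the factor $\tau$ is obtained in \cite{ZS}. Here we must combine the two while keeping a spectral gap at every temperature.

Fix a smooth nondecreasing function $\vartheta$ that vanishes on $(-\infty,0]$, equals $1$ on $[1,\infty)$ and has $\vartheta'\le2$. Put
\begin{gather*}
a=10\sqrt\ell,\qquad h=336a^2,\qquad\lambda=4ah,\qquad S=\sqrt B/3,\qquad T=\lfloor S/(3\lambda)\rfloor-1,\\
D=a^2\sqrt S,\qquad d_0=\lceil400a^4D^2\rceil,\qquad R=\sqrt{d_0}+5D .
\end{gather*}
Let $b\in[1,\sqrt{2\ell}]$ be a parameter and $K=e^{b^2/2}\le e^\ell$. If $C$ is large, then $a$ is as large as we wish, $T\ge1$ is of order $\sqrt B/\ell^{3/2}$, and $d\ge d_0+2$. We take $d=d_0+2$. Further coordinates, on which $F$ does not depend, affect none of the arguments.

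Define the following smooth functions of one variable:
\begin{align*}
\psi(z)&=48a\int_0^z\big(1-\vartheta(u/a-6)\big)\,du,&\phi(z)&=\vartheta\big(a(z-b)\big)\,\psi(z),\\
\gamma(z)&=\vartheta(z/a-1),&c_j(s)&=\vartheta\Big(\frac{s-2S/3}{\lambda}-j+1\Big),\\
\Gamma(s)&=S\int_{-\infty}^s\vartheta(u/S+2)\,\vartheta(3-u/S)\,du,&\chi(r)&=1-\vartheta\Big(\frac{r-\sqrt{d_0}}{D}-4\Big).
\end{align*}
We shall use these properties.
\begin{itemize}
\item The function $\psi$ is concave, equals $48az$ for $z\le6a$, and is constant for $z\ge7a$.
\item The reward $\phi$ is nondecreasing with values in $[0,h]$. It vanishes for $z\le b$ and equals $\psi$ for $z\ge b+1/a$.
\item The gate $\gamma$ is $0$ for $z\le a$ and $1$ for $z\ge2a$.
\item The switches $c_1,\dots,c_{T+1}$ rise from $0$ to $1$ one after another inside $[2S/3,S]$, and $\sum_jc_j'\le2/\lambda$.
\item We have $0\le\Gamma\le5S^2$ and $0\le\Gamma'\le S$, with $\Gamma'=S$ on $[-S,2S]$.
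\item The cutoff $\chi$ is $1$ for $r\le\sqrt{d_0}+4D$ and $0$ for $r\ge R$.
\end{itemize}

Write $x=(y,s,w)\in\R\times\R\times\R^{d_0}$. An instance is given by orthonormal vectors $v_1,\dots,v_T\in\R^{d_0}$ and a sign $\xi$. Put $z_j=\langle v_j,w\rangle$ for $j\le T$ and $z_{T+1}=\xi y$. With the convention $\gamma(z_0)=1$, let
\begin{equation}\label{eq:F}
H(x)=\sum_{j=1}^{T+1}c_j(s)\,\gamma(z_{j-1})\,\phi(z_j),\qquad F(x)=-B+\Gamma(s)+\chi(|w|)\,H(x).
\end{equation}
The coordinate $s$ is the clock: under $\pi_\beta$ it stays near $\beta S$. When it passes the $j$th switch, $z_j$ moves beyond $2a$ and opens the next gate. Driving the clock over a distance $S$ uses a range of order $S^2$ in $F$. This is where the square root comes from.

\begin{prop}\label{prop:hard}
There are absolute constants $C_0,C_1\ge1$ such that every instance \eqref{eq:F} satisfies:
\begin{itemize}
\item[(i)] $-B\le F\le0$ and $\|\nabla^2F\|_{\rm op}\le C_1a^4-1$;
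\item[(ii)] $C_P(\pi_\beta)\le C_0Ka^2$ for all $\beta\in[0,1]$;
\item[(iii)] $\pi(\xi y>0)\ge0.9$.
\end{itemize}
\end{prop}

\begin{proof}[Proof of (i)]
We have $0\le H\le(T+1)h\le S/(12a)$ and $\Gamma\le5B/9$, so $-B\le F\le0$. Next, $\phi'=O(a^3)$ and $\phi''=O(a^4)$. Hence, for large $a$,
\begin{equation}\label{eq:grad}
0\le\partial_{z_j}H=O(a^3),\qquad0\le\partial_sH\le1,\qquad|\nabla H|=O(a^{3/2}\sqrt S)\le D/2 .
\end{equation}
Since $|\chi'|H\le2S/D\le D/2$, we also have $|\nabla_wF|\le D$. The Hessian of $H$ is tridiagonal in the variables $z_j$, and at each point at most one $c_j$ has a nonzero derivative. So $\|\nabla^2H\|_{\rm op}=O(a^4)$. The terms involving derivatives of $\chi$ are $O(|\nabla H|/D+H/D^2)=O(1)$, and $\Gamma''=O(1)$.
\end{proof}

Parts (ii) and (iii) are proved in the Appendix.

\subsection{Proof of Theorem \ref{thm:lower}}

Enlarge $C_1$ so that $L=C_1a^4$ satisfies $L\ge36a^4$ and $\partial_{z_j}H\le L/(2a)$. Choose $b$ so that $K=\tau/(C_0a^2L)$. The hypotheses give $b\in[1,\sqrt{2\ell}]$. By Proposition \ref{prop:hard}, all instances lie in $\mathcal C(d,B,L,\tau)$, and
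\begin{equation}\label{eq:sep}
\xi I\ge0.8 .
\end{equation}

Let $(v_1,\dots,v_T)$ be a uniformly random orthonormal system and $\xi$ an independent fair sign. Consider an algorithm making at most $Q\le e^\ell$ calls. Let $\omega$ consist of its own random seed and the Brownian motions of the calls. We shall find an event of probability at least $3/4$, depending only on $\omega$ and the $v_j$, on which the output is the same for both values of $\xi$. On that event, by \eqref{eq:sep}, the output is within $1/2$ of $I$ for at most one value of $\xi$. The average success probability is then at most $5/8<2/3$, so the algorithm fails on some instance.

For $0\le k\le T$, let $F_k$ be defined as in \eqref{eq:F} with the sum restricted to $j\le k$. It depends on $v_1,\dots,v_k$ only, and not on $\xi$.

\medskip\noindent\emph{Entry points.} While $|w|>R$, the path of a call does not depend on the instance. Its \emph{entry point} is the value of $w$ at the first time when $|w|\le R$. If there is no such time, we set it to $0$. The entry point is determined by the starting point and the Brownian motion.

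Let $W^{(i)}$ be the $w$-component of the Brownian motion of call $i$. Let $E_1$ be the event that $\sup_{u\le1/L}|\langle v_j,W^{(i)}_u\rangle|\ge1/(6a)$ for some $i\le Q$ and $j\le T$. Then
\[
\Prob(E_1)\le2QTe^{-L/(72a^2)}\le2QTe^{-a^2/2}.
\]
For $j\le T$, the drift of $z_j$ is
\[
-z_j+\beta\chi'(|w|)H\,z_j/|w|+\beta\chi(|w|)\,\partial_{z_j}H .
\]
When $z_j\ge0$, this is at most $L/(2a)$, because $\chi'\le0$. Outside $E_1$, the noise changes $z_j$ by less than $1/(2a)$ over any time interval of a call. Hence, outside $E_1$, from the entry time onwards,
\begin{equation}\label{eq:slow}
z_j\le\max\{\langle v_j,w_{\rm entry}\rangle,0\}+1/a,\qquad j\le T .
\end{equation}

Given $v_1,\dots,v_k$, each later $v_j$ is uniform on the unit sphere of a subspace of dimension at least $d_0-T$. Our choice of $d_0$ gives $(d_0-T)/R^2\ge1-a^{-2}$. The usual bound for spherical caps \cite[Lemma 2.2]{Ball} therefore gives, for fixed $|w|\le R$, $j>k$ and $0<u\le a$,
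\begin{equation}\label{eq:cap}
\Prob\big(\langle v_j,w\rangle\ge u\mid v_1,\dots,v_k\big)\le e^{-(d_0-T)u^2/(2R^2)}\le2e^{-u^2/2}.
\end{equation}

\medskip\noindent\emph{Proof of (i).} Suppose $Q\le TK/60$, a quantity of order $\tau\sqrt B/\ell^{9/2}$ and less than $e^\ell$. We define a simulated run with a counter $k$, initially $0$. When a call has entry point $w$, we first increase $k$ by one if $\langle v_{k+1},w\rangle\ge b-1/a$. We then answer the call using $F_k$. We abandon the simulation if $k$ reaches $T$. The simulated run does not depend on $\xi$.

Let $E_2$ be the event that some simulated entry point has $\langle v_j,w\rangle\ge a/2$, with $j$ larger than the value of the counter just before that call. Let $E_3$ be the event that the counter reaches $T$.

Outside $E_1\cup E_2\cup E_3$, the real and simulated runs coincide for both signs. To see this, suppose that they agree before some call, and let $k$ be the counter used to answer it. Before the entry time the real path lies in $\{|w|>R\}$, where $F=F_k$. After the entry time, \eqref{eq:slow} leaves two cases.
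\begin{itemize}
\item If the counter was not increased, then $z_{k+1}<b$, and $z_j<a$ for $k<j\le T$.
\item If the counter has just been increased to $k$, then $z_j<a$ for $k\le j\le T$.
\end{itemize}
In both cases all terms of $H$ with index larger than $k$ vanish. So the real path stays in an open set on which $F=F_k$. By pathwise uniqueness it equals the simulated path, and all derivatives along it agree.

It remains to bound the probabilities of $E_2$ and $E_3$. For $k<T$, let \emph{phase $k$} consist of the calls made when the counter equals $k$ just before the call. Condition on $\omega$ and $v_1,\dots,v_k$. This determines whether phase $k$ begins, and the run up to its beginning. It also determines the continuation of the run with the counter frozen at $k$. The entry points of phase $k$ are thus an initial segment of a fixed list of at most $Q$ points. By \eqref{eq:cap},
\[
\Prob(E_2)\le2QT^2e^{-a^2/8}.
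\]
Also by \eqref{eq:cap}, each point of the list would increase the counter with probability at most $2e^{-(b-1/a)^2/2}\le3/K$. So phase $k$ ends with an increase after at most $K/30$ calls with probability at most $1/10$. On $E_3$, at least $T/2$ phases end in this way, since $Q\le TK/60$. Markov's inequality gives $\Prob(E_3)\le1/5$. Since $Q,T\le e^\ell$ and $a^2=100\ell$, the three events together have probability at most $1/4$. This proves (i).

\medskip\noindent\emph{Proof of (ii).} Suppose there are at most $T$ rounds. In the simulated run, answer all calls of round $k$ using $F_k$. The entry points of round $k$ then depend only on $\omega$ and $v_1,\dots,v_{k-1}$. By \eqref{eq:cap}, except with probability $2QT^2e^{-a^2/8}$, every entry point of every round $k$ has $\langle v_j,w\rangle<a/2$ for all $j\ge k$. Outside this exceptional event and $E_1$, the second case above applies to every call, and the real and simulated runs coincide. Since $T$ is of order $\sqrt B/\ell^{3/2}$, this proves (ii).\qed

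\section{A Toy Example: A Normal Location Model}\label{sec:toy}

This example shows that under Assumption \ref{ass} the classical burn-in can really be of order $\tau B$. Let $\pi_0=N(0,1)$ and $F(x)=-(x-2\mu)^2/2$ with $\mu\ge3$. Then $\pi=N(\mu,1/2)$, and (A.1) holds with $B=\lceil(2\mu+1)^2/2\rceil$.

Under $\pi_\beta$, the variable $u=-\ln\pi_\beta((-\infty,x])$ is standard exponential. Let $P_\beta$ be the lazy Metropolis chain in the variable $u$, with increments uniform on $[-1,1]$. This chain is reversible and geometrically ergodic \cite{MT}, and in the variable $u$ it does not depend on $\beta$ or $\mu$. So (A.2) holds with an absolute constant $\tau$.

Take $f(x)=\sgn(x-\mu)$, so that $I=0$. With probability greater than $0.8$, a draw from the prior has $x\le1$, and then $u\ge(\mu-1)^2$ at $\beta=1$. The posterior median corresponds to $u=\ln2$. Hence $f(X_i)=-1$ during the first $(\mu-1)^2-1$ steps of $P_1$. No choice of $t$ and $n$ gives a useful average until $t+n$ is of order $B$. Theorem \ref{thm:conf} reaches any fixed precision and confidence with $O(\sqrt B\ln^3B)$ transitions of the same family of kernels.

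\section{Concluding Remarks}

When every tempered posterior has a spectral gap, the burn-in suggested by geometric convergence bounds can be reduced from $B$ to about $\sqrt B$ relaxation times. Annealing achieves this. In the worst case, neither derivatives of the likelihood nor queries at arbitrary points can improve on it, and parallel runs do not remove the factor $\sqrt B$.

We have not optimised the constants or the logarithmic factors, and the constants in Theorem \ref{thm:burn} are too large for routine use. The lower bound concerns burn-in, so it makes the total cost \eqref{eq:total} optimal only when that term dominates. We make no optimality claim for the term $\tau\sigma^2/\varepsilon^2$ or for the dependence on $\alpha$. The two bounds match up to logarithms when transitions are counted. When gradient evaluations are counted, the additional factor of Remark \ref{rem:grad} remains.

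\appendix
\section{The Poincar\'e Inequality for the Hard Instances}

We prove parts (ii) and (iii) of Proposition \ref{prop:hard}. As in proofs based on drift functions \cite{BBCG}, we combine a Poincar\'e inequality on a central set with a bound on its complement. Throughout, $g$ is smooth and bounded with bounded gradient.

\begin{lemma}\label{lem:shift}
Let $p$ be a density on $\R^d$, $v$ a unit vector and $A$ a Borel set. Suppose that for all $x\in A$ we have $p(x)\le K'p(x+uv)$ for $0\le u\le r$, and $p(x)\le\delta\,p(x+rv)$. Then
\[
\int_Ag^2p\le2K'r^2\int(\partial_vg)^2p+2\delta\int g^2p .
\]
\end{lemma}

\begin{proof}
We have $g(x)^2\le2r\int_0^r(\partial_vg)^2(x+uv)\,du+2g(x+rv)^2$. Multiply by $p(x)$, use the hypotheses and integrate over $A$.
\end{proof}

\begin{lemma}\label{lem:link}
For $\theta\in[0,1]$, let $p_\theta$ be the density on $\R$ proportional to $e^{\theta\phi(z)-z^2/2}$. Then $C_P(p_\theta)=O(Ka^2)$. If $\theta\ge1/2$ and $z\le2a$, then
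\[
p_\theta(z)\le2K\,p_\theta(z+u)\quad\text{for }0\le u\le4a,\qquad p_\theta(z)\le e^{-a^2}p_\theta(z+4a).
\]
\end{lemma}

\begin{proof}
Let $b_1=b+1/a$, and let $\bar z$ be the point of $[0,b_1]$ nearest to $z$. Put $\tilde p(z)=p_\theta(z)e^{(\bar z^2-b_1^2)/2}$. Since $b\le a/7$, we have $\tilde p\le p_\theta\le2K\tilde p$. The function $\tilde p$ is nondecreasing on $(-\infty,b_1]$ and log-concave on $[b_1,\infty)$. It is proportional to $e^{-z^2/2}$ on each of $(-\infty,0]$ and $[7a,\infty)$. So it is unimodal with a mode $z_*\in[0,7a]$. Using monotonicity inside $[0,7a]$ and the Gaussian form outside, we obtain
\begin{align*}
\int_u^\infty(z-z_*)\,\tilde p(z)\,dz&=O(a^2)\,\tilde p(u)\quad(u\ge z_*),\\
\int_{-\infty}^u(z_*-z)\,\tilde p(z)\,dz&=O(a^2)\,\tilde p(u)\quad(u\le z_*).
\end{align*}
Now $(g(z)-g(z_*))^2\le(z-z_*)\int_{z_*}^zg'(u)^2du$. By Fubini's theorem, $\int(g-g(z_*))^2\tilde p\le O(a^2)\int g'^2\tilde p$. Hence $C_P(p_\theta)=O(Ka^2)$.

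Let $\theta\ge1/2$. On $[b_1,6a]$ we have $(\ln\tilde p)'=48a\theta-z>0$. So $\tilde p$ is nondecreasing on $(-\infty,6a]$, which gives the first inequality. For the second, if $z\le-3a$, the Gaussian factor alone gains $e^{4a^2}$. If $-3a\le z\le2a$, then $\phi(z+4a)-\phi(z)\ge48a^2$, while the Gaussian factor loses at most $e^{18a^2}$. The net gain is at least $e^{6a^2}$.
\end{proof}

\subsection{Without the radial cutoff}

Fix $\beta$, and let $\bar\pi$ have density proportional to $\exp(\beta\Gamma(s)+\beta H(x)-|x|^2/2)$. Let $j_*$ be the least $j\le T+1$ with $c_j(\beta S)<1$, and put $j_*=T+2$ if there is none. Then $c_j(\beta S)=0$ for $j>j_*$, and $\beta\ge2/3$ if $j_*>1$. Define
\[
\mathcal W=\{|s-\beta S|\le2a\},\qquad\mathcal M=\mathcal W\cap\{z_j\ge2a\text{ for all }j<j_*\}.
\]
On $\mathcal W$ we have
\begin{equation}\label{eq:frozen}
\sum_j|c_j(s)-c_j(\beta S)|\le4a/\lambda=1/h .
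\end{equation}

The complement of $\mathcal M$ is covered by the sets $\{s>\beta S+2a\}$ and $\{s<\beta S-2a\}$, together with
\[
A_j=\mathcal W\cap\{\gamma(z_{j-1})=1,\ z_j<2a\},\qquad j<j_* .
\]
We have $\partial_s\ln\bar\pi=\beta\Gamma'(s)-s+\beta\,\partial_sH$. By \eqref{eq:grad}, this is at most $1-a$ for $s\ge\beta S+a$ and at least $a$ for $s\le\beta S-a$. So Lemma \ref{lem:shift} applies to the first two sets, with a shift of $s$ towards $\beta S$ and with $r=a$, $K'=1$, $\delta=e^{-a^2/2}$.

On the line through a point of $A_j$ along which only $z_j$ varies, $\bar\pi$ is $p_\theta(z_j)$ times a nondecreasing function of $z_j$. Here $\theta=\beta c_j(s)\ge1/2$ by \eqref{eq:frozen}, and the nondecreasing factor comes from the gate in term $j+1$. By Lemma \ref{lem:link}, Lemma \ref{lem:shift} applies with $r=4a$, $K'=2K$ and $\delta=e^{-a^2}$.

The directions of $s,z_1,\dots,z_{T+1}$ are orthogonal, and $2(T+3)e^{-a^2/2}\le1/100$. Summing these inequalities gives
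\begin{equation}\label{eq:outside}
\int_{\mathcal M^c}g^2\,d\bar\pi\le64Ka^2\int|\nabla g|^2d\bar\pi+\frac1{100}\int g^2\,d\bar\pi .
\end{equation}

On $\mathcal M$, the function $\Gamma$ is affine. By \eqref{eq:frozen}, $H$ differs there by at most $1$ from
\[
\sum_{j<j_*}\psi(z_j)+c_{j_*}(\beta S)\,\phi(z_{j_*}),
\]
where the last term is absent if $j_*=T+2$. So $\bar\pi(\cdot\mid\mathcal M)$ is a bounded perturbation, as in (P2), of a product measure. At most one factor of this product is a density $p_\theta$, and all the others are covered by (P3). By (P1) and Lemma \ref{lem:link}, for every $g$ there is a constant $c$ with
\[
\int_{\mathcal M}(g-c)^2d\bar\pi\le O(Ka^2)\int|\nabla g|^2d\bar\pi .
\]
Adding \eqref{eq:outside} for $g-c$, and separately taking $g=1$ in \eqref{eq:outside}, we obtain
\begin{equation}\label{eq:bar}
\bar C:=C_P(\bar\pi)=O(Ka^2),\qquad\bar\pi(\mathcal M)\ge0.99 .
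\end{equation}

\subsection{Restoring the cutoff}

Let $r=|w|$, $r_0=\sqrt{d_0}$ and $\mathcal O=\{r\ge r_0+3D\}$. Let $\mu\propto e^{-U}$ be either $\pi_\beta$ or $\bar\pi$. In both cases $|\nabla_wU-w|\le D$. Put $\varrho=\min\{1,e^{r-r_0-3D}\}$, and consider the Lipschitz vector field $\mathbf u=\varrho\,w/\max\{r,r_0\}$ in the $w$-variables. It satisfies $|\mathbf u|\le\varrho\le1$ and $\operatorname{div}\mathbf u\le\varrho\,(r_0+1)$. Integration by parts gives
\[
\int\big(\langle\mathbf u,\nabla U\rangle-\operatorname{div}\mathbf u\big)g^2\,d\mu=2\int g\,\langle\mathbf u,\nabla g\rangle\,d\mu\le\int\varrho\,g^2\,d\mu+\int|\nabla g|^2d\mu .
\]
Therefore
\[
\int\varrho\Big(\frac{r^2}{\max\{r,r_0\}}-r_0-D-2\Big)g^2\,d\mu\le\int|\nabla g|^2d\mu .
\]
The bracket is at least $1$ for $r\ge r_0+2D$. Elsewhere it is at least $-2r_0$, and there $\varrho\le e^{-D}$. Since $r_0\le21D^2$ and $D\ge a^2$, we have $2r_0e^{-D}\le e^{-a^2/2}$. Hence
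\begin{equation}\label{eq:radial}
\int_{\mathcal O}g^2\,d\mu\le\int|\nabla g|^2d\mu+e^{-a^2/2}\int g^2\,d\mu .
\end{equation}

Let $\zeta=1-\vartheta((r-r_0)/D-3)$. Then $\zeta=1$ outside $\mathcal O$ and $|\nabla\zeta|\le\mathbf 1_{\mathcal O}$. On the support of $\zeta$ we have $\chi=1$, so $\pi_\beta$ and $\bar\pi$ are proportional there. Subtract a constant from $g$ so that $\bar\pi(\zeta g)=0$. The Poincar\'e inequality for $\bar\pi$, applied to $\zeta g$, gives
\[
\int\zeta^2g^2\,d\pi_\beta\le2\bar C\int|\nabla g|^2d\pi_\beta+2\bar C\int_{\mathcal O}g^2\,d\pi_\beta .
\]
Together with \eqref{eq:radial}, this yields
\[
\int g^2\,d\pi_\beta\le(4\bar C+1)\int|\nabla g|^2d\pi_\beta+(2\bar C+1)e^{-a^2/2}\int g^2\,d\pi_\beta .
\]
The last coefficient is at most $1/2$, because $K\le e^\ell$ and $a^2=100\ell$. So $C_P(\pi_\beta)\le8\bar C+2=O(Ka^2)$, which is part (ii).

Finally let $\beta=1$. Then $j_*=T+2$, so $\mathcal M\subset\{\xi y\ge2a\}$. Taking $g=1$ in \eqref{eq:radial} shows that $\pi(\mathcal O)$ and $\bar\pi(\mathcal O)$ are at most $e^{-a^2/2}$. The two measures agree after conditioning on $\mathcal O^c$. Part (iii) now follows from \eqref{eq:bar}.\qed

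\end{document}
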